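\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{M}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\EL}{EL}

\begin{document}
\title[Rational maps with arbitrary post-critical sets]
{A Thurston type theorem for rational maps with arbitrary infinite
post-critical sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston's characterization of post-critically finite rational maps
has been extended to sub-hyperbolic maps and to a few other classes.
We prove a characterization which covers every rational map with an
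infinite post-critical set. Let a branched covering be holomorphic near
a compact invariant set $Q$ containing its post-critical set, with
arbitrary dynamics on $Q$. It is realized by a rational map if and only
if it is expanding off $Q$ and has no Thurston lamination. The
realization is unique, and Thurston's algorithm converges to it.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $f:S^2\to S^2$ is a branched covering of the Riemann sphere
of degree $d\ge2$, and the post-critical set $P_f$ is the closure of the
forward orbits of its critical values. Branched coverings and
homeomorphisms of the sphere preserve orientation. Put
$\phi_0=\mathrm{id}$, and let $\phi_{n+1}$ be the unique homeomorphism
fixing $0,1,\infty$ such that
\begin{equation}\label{alg}
\phi_n\circ f\circ\phi_{n+1}^{-1}\quad\text{is a rational map.}
\end{equation}
This is Thurston's algorithm. Using it, Thurston proved that if $P_f$ is
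finite and the orbifold is hyperbolic, then $f$ is equivalent to a
rational map exactly when it has no Thurston obstruction \cite{DH}.

For infinite $P_f$ one assumes that $f$ is already holomorphic where the
critical orbits accumulate. If they accumulate only on attracting
cycles, Thurston's criterion remains valid. This sub-hyperbolic theorem
goes back to Cui, Jiang and Sullivan \cite{CJS}, and was proved by Zhang
and Jiang \cite{ZJ} and by Cui and Tan \cite{CT1}. Cui and Tan \cite{CT2}
then allowed parabolic cycles. Zhang \cite{Zh} and Wang \cite{Wa} treated
certain maps with rotation domains of bounded type. Criteria of other
kinds were given by Ha\"issinsky and Pilgrim \cite{HP1} for
semi-hyperbolic maps with empty Fatou set, and by D.~Thurston \cite{Th}
for hyperbolic post-critically finite maps. Milnor \cite{Mi} asked when
the algorithm converges without critical finiteness; see \cite{RL} for a
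partial answer.

Each of these characterizations restricts the dynamics on $P_f$. Our
purpose is to give one which does not. The set $P_f$ may be a Cantor set
or a continuum, it may have positive area, and it may carry Cremer points,
infinitely renormalizable dynamics, or boundaries of rotation domains
with any rotation numbers. We begin with the definitions.

\begin{definition}
The pair $(f,Q)$ is \emph{semi-rational} if $P_f$ is infinite, $Q$ is a
compact set with $P_f\cup f(Q)\subset Q$, and $f$ is holomorphic near
$Q$. We write $X=S^2\setminus Q$ and normalize so that
$0,1,\infty\in Q$. A \emph{trapped set} is a set
$$
\Lambda(U)=\{z\mid f^n(z)\in\overline U\text{ for all }n\ge0\},
$$
where $U$ is an open neighborhood of $Q$.
\end{definition}

A homeomorphism $h$ of the sphere is \emph{$K$-quasiconformal on} a
trapped set $\Lambda$ if, for every finite $E\subset\Lambda$, it is
isotopic rel $E$ to a $K$-quasiconformal map. By compactness, $h$ then
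agrees on $\Lambda$ with a $K$-quasiconformal map $\psi$. If moreover
$\bar\partial\psi=0$ almost everywhere on $\Lambda$, we say that $h$ is
\emph{conformal on} $\Lambda$. This does not depend on $\psi$, since
Sobolev maps which agree on a set have the same derivative almost
everywhere on it.

\begin{definition}
A \emph{realization} of $(f,Q)$ is a homeomorphism $h$, conformal on some
trapped set, such that $g=hfh^{-1}$ is rational and $h(Q)$ contains the
Siegel disks and Herman rings of $g$.
\end{definition}

A realization is holomorphic near the attracting cycles in $Q$, so in the
sub-hyperbolic case it is a CLH-equivalence in the sense of \cite{ZJ}.
Every rational map $g$ with $P_g$ infinite occurs: take for $Q$ the union
of $P_g$ and the closures of the rotation domains.

\begin{definition}
We say that $f$ is \emph{expanding off $Q$} if, for every closed Jordan
disk $D\subset X$, the largest diameter of a component of $f^{-n}(D)$
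tends to zero.
\end{definition}

Recall that a multicurve $\Gamma$ in $X$ is a finite set of disjoint,
pairwise non-homotopic simple closed curves in $X$, each with at least
two points of $Q$ on either side. Its Thurston matrix has as
$(\gamma,\gamma')$ entry the sum of $1/\deg(f|\alpha)$ over the
components $\alpha$ of $f^{-1}(\gamma')$ homotopic to $\gamma$ in $X$. We
call $\Gamma$ a \emph{Thurston obstruction} if the leading eigenvalue is
at least $1$; we do not require $\Gamma$ to be stable. When $Q$ is large,
$X$ contains too few curves, and we must consider families of curves
which may pass through $Q$.

A \emph{curve} is a path in $S^2$ up to reparametrization. The space of
curves carries the uniform distance modulo reparametrization. Two curves
\emph{cross} if, in some topological chart $(-2,2)^2$, one of them has a
subcurve in $\{|y|<1\}$ joining $\{x<-1\}$ to $\{x>1\}$, and the other
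has a subcurve in $\{|x|<1\}$ joining $\{y<-1\}$ to $\{y>1\}$.

A \emph{ring} $R$ is a closed annulus bounded by two disjoint Jordan
curves. A curve \emph{traverses} $R$ if its ends lie in different
components of $S^2\setminus R$. Given rings $T_1,\dots,T_k$ with weights
$c_i\ge0$, let $c(\gamma)$ be the supremum of $\sum_jc_{i_j}$ over all
systems of non-overlapping subcurves $\gamma_j$ of $\gamma$ such that
$\gamma_j$ traverses $T_{i_j}$. A \emph{pull-back} of a set is a
component of its preimage under some $f^n$, $n\ge0$.

\begin{definition}
A \emph{Thurston lamination} is a Borel probability measure $\nu$ on the
space of non-constant curves with the following properties.
\begin{itemize}
\item[(L1)] If $\gamma,\gamma'$ belong to the support of $\nu$ (possibly
$\gamma=\gamma'$) and $n\ge0$, then $f^n(\gamma)$ and $f^n(\gamma')$ do
not cross.
\item[(L2)] For every ring $R$ lying in a closed Jordan disk in $X$ there
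is a constant $C$ such that, for all pull-backs $T_1,\dots,T_k$ of $R$
and all weights $c_i$,
$$
\int c(\gamma)\,d\nu(\gamma)\le C\Big(\sum c_i^2\Big)^{1/2}.
$$
\item[(L3)] There is a trapped set $\Lambda$ such that, for every $n\ge0$
and every quasiconformal map $\psi$, the set
$\psi(f^n(\gamma)\cap\Lambda)$ has zero linear measure for $\nu$-almost
every $\gamma$.
\end{itemize}
The curves in the support of $\nu$ are called \emph{leaves}.
\end{definition}

Conditions (L1) and (L2) are topological, and (L2) plays the role of
Thurston's inequality. As an illustration, suppose that an annulus is
covered with degrees $d_i$ by disjoint essential subannuli, and give the
resulting Cantor set of circles a Bernoulli measure $(p_i)$. The sum, over
the pull-backs of level $n$ of a small disk, of the squared measure of
the circles meeting them grows like $(\sum d_ip_i^2)^n$. This can be kept
bounded exactly when $\sum1/d_i\ge1$; compare \cite{HP2}. Condition (L3)
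discards families such as the invariant circles of a Siegel disk.

\begin{M}
Let $(f,Q)$ be a semi-rational pair. Then $(f,Q)$ has a realization if
and only if $f$ is expanding off $Q$ and has no Thurston lamination. In
this case there is exactly one realization $h$ fixing $0,1,\infty$, and
the homeomorphisms $\phi_n$ of Thurston's algorithm converge uniformly to
$h$.
\end{M}

For sets $Q$ of the shape used in \cite{ZJ}, laminations can be replaced
by multicurves, whatever the dynamics on $Q$. We say that $f$ is
\emph{expanding up to $Q$} if there are $\eta>0$ and $\epsilon_n\to0$
such that every lift by $f^n$ of a curve in $X$ of diameter less than
$\eta$ has diameter at most $\epsilon_n$. This implies expansion off $Q$.

\begin{theorem}\label{jordan}
Let $(f,Q)$ be semi-rational and expanding up to $Q$. Suppose that $Q$ is
a disjoint union of finitely many points and closed Jordan disks, each
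meeting $P_f$. Then the following are equivalent: $(f,Q)$ has a
realization; there is no Thurston lamination; there is no Thurston
obstruction.
\end{theorem}

In \cite{ZJ} the disks are mapped compactly into one another. Here they
may also be closures of Siegel disks or of immediate basins, with
recurrent critical points on their boundaries.

Next, let $J_f$ be the complement of the largest open set on which
$\dist(f^n,Q)\to0$ locally uniformly. If $J_f$ is thin, nothing can
obstruct.

\begin{corollary}\label{thin}
Let $(f,Q)$ be semi-rational and expanding off $Q$. If some countable set
meets every arc in $J_f$, then $(f,Q)$ has a realization. This is the
case if $J_f$ is a locally connected continuum which is the boundary of
one of its complementary components, as a polynomial Julia set is.
\end{corollary}

In general multicurves do not suffice.

\begin{proposition}\label{example}
There is a semi-rational pair $(f,P_f)$, expanding off $P_f$, which has
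no Thurston obstruction and is not combinatorially equivalent to any
rational map.
\end{proposition}

\begin{remark}
The Main Theorem produces a conjugacy, so its conditions concern the map
$f$ itself. An isotopy class contains a realizable map if and only if it
contains an expanding semi-rational one without Thurston laminations. We
do not obtain a criterion for a class to contain an expanding map. In
particular we do not reprove the sub-hyperbolic theorem. We use it for
Theorem~\ref{jordan}, and nowhere else.
\end{remark}

The proof follows the plan of \cite{ZJ}: bounded geometry gives a rational
map, and the absence of obstructions gives bounded geometry. There, the
infinite part of $P_f$ is surrounded by shielding rings on which all the
$\phi_n$ are conformal. Such rings do not exist in our setting. Instead we
follow each orbit until it first leaves a neighborhood of $Q$, and pull
back one of finitely many fixed rings along it. The resulting rings are
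small compared with their distance from $Q$, and $\phi_n$ is conformal
outside the disks which they bound. Hence finitely many moduli control
all others, and they do so \emph{linearly}. If these moduli degenerate,
linearity allows us to pass to a limit of the extremal curve families.
This limit is a Thurston lamination.

Several ideas are borrowed. Condition (L2) is a form of Cannon's
combinatorial modulus \cite{Ca}. Working at a moment of greatest
degeneration, when wide families cannot cross, is the method of Kahn
\cite{Ka}. Lemma~\ref{pull} is Sullivan's pull-back argument,
Lemma~\ref{line} is a variant of McMullen's argument on line fields
\cite[Chapter~3]{Mc}, and the covering argument of \S6 is modeled on
Heinonen and Koskela \cite{HK}.

In \S2 we construct the shielding rings, and in \S3 we define bounded
geometry. In \S4 we show that bounded geometry gives a unique
realization. In \S5 we construct a lamination when bounded geometry
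fails. In \S6 we prove the ``only if'' part of the Main Theorem. The
three other results are proved in \S7.

\section{Shielding rings along orbits}

Distances, balls and areas are spherical. For a ball $b$, we write
$\lambda b$ for the concentric ball with $\lambda$ times the radius.
Constants $C$ never depend on $n$. If $Q=S^2$, then $f$ is rational and
the Main Theorem is trivial, so let $X\ne\emptyset$.

In \S\S2--5 we assume that $f$ is expanding off $Q$. Then, for compact
$K\subset X$ and $\eta>0$, there is $\delta>0$ such that all pull-backs
of all balls $B(w,\delta)$, $w\in K$, have diameter less than $\eta$. For
high iterates this follows by covering $K$ with finitely many disks, and
for each of the remaining iterates by continuity of the inverse branches.

Fix open sets $Q\subset U\Subset U_1\Subset V$ such that $f$ is
holomorphic on $V$ and $\overline{U_1}\ne S^2$. Put $\Lambda=\Lambda(U)$.

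\begin{lemma}\label{rings}
There are round rings $R_1,\dots,R_p$, lying in round closed disks in
$X$, whose inner disks cover $S^2\setminus U$, with the following
property. Let $j\ge0$ be the first time that $f^j(z)\notin U_1$. Then
there is $r\le10^{-5}$ such that $B(z,10^4r)\cap\Lambda=\emptyset$ and a
component of some $f^{-j}(R_a)$ separates $\overline{B(z,5r)}$ from
$S^2\setminus B(z,12r)$.
\end{lemma}

\begin{proof}
Choose $\delta$ so that, for $w\notin U_1$, the ball $B(w,\delta)$ misses
$\overline U$ and its pull-backs have diameter less than $1/10$ and less
than $\dist(U_1,S^2\setminus V)$. Let $w=f^j(z)$, and let $I$ be the
branch of $f^{-j}$ on $B(w,\delta)$ with $I(w)=z$. The successive
pull-backs lie in $V$, so $I$ is holomorphic and univalent. Its image
misses $\Lambda$, because $f^j(\Lambda)\subset\overline U$.

By Koebe's theorem there is $\epsilon>0$, independent of $z$, such that
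$20\epsilon<\dist(Q,S^2\setminus U)$ and, with $r=\epsilon|I'(w)|$,
\begin{gather*}
\overline{B(z,5r)}\subset I(B(w,6\epsilon)),\qquad
I(B(w,11\epsilon))\subset B(z,12r),\\
B(z,10^4r)\subset I(B(w,\delta)).
\end{gather*}
Take a finite $\epsilon$-net $\{w_a\}$ in $S^2\setminus U$ and put
$R_a=\{8\epsilon\le\dist(\cdot,w_a)\le9\epsilon\}$.
\end{proof}

An \emph{$n$-metric} $\sigma$ is a Borel conformal metric for the complex
structure in which $\phi_n$ is holomorphic. We write $\ell_\sigma(\gamma)$
for the length of $\gamma$, taken to be infinite if $\phi_n(\gamma)$ is
not rectifiable. By \eqref{alg}, the pull-back of an $(n-m)$-metric by
$f^m$ is an $n$-metric. The \emph{width} of a ring $R$ is
$$
W_n(R)=1/\operatorname{mod}\phi_n(\operatorname{int}R).
$$
It is the least area of an $n$-metric giving length at least $1$ to all
curves which join the two boundary components of $R$. Put
$$
A_n=\max\{W_k(R_a)\mid k\le n,\ 1\le a\le p\}.
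$$
Note that $A_n\ge A_0>0$. The open set
$\Delta_n=\{z\mid z,\dots,f^{n-1}(z)\in U_1\}$ contains $\Lambda$. The
map $f^n$, and hence $\phi_n$, is holomorphic on $\Delta_n$.

\begin{lemma}[Shielding Lemma]\label{shield}
For every $n$ there are finitely many disjoint balls $b_i=B(z_i,r_i)$,
with $r_i\le10^{-5}$ and $10^4b_i\cap\Lambda=\emptyset$, having the
following property. Let $\rho\ge0$ be a Borel function and put
$c_i=24r_i\sup_{\overline{12b_i}}\rho$. Then there is an $n$-metric
$\sigma$ such that
$$
\area(\sigma)\le\int\rho^2+A_n\sum c_i^2,
$$
and such that the following hold.
\begin{enumerate}
\item A curve which meets $\overline{5b_i}$ and is not contained in
$12b_i$ has $\sigma$-length at least $c_i$.
\item Every curve $\gamma$ can be changed into a curve $\gamma^*$ with
$\int_{\gamma^*}\rho\,ds\le\ell_\sigma(\gamma)$ in the following way.
Finitely many subcurves, each lying in some $\overline{12b_i}$, are
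replaced by geodesic segments with the same ends. Possibly a terminal
subcurve, which starts in some $\overline{5b_i}$ and stays in $12b_i$, is
deleted.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{rings} assigns a ball to each point of the compact set
$S^2\setminus\Delta_n$. By Vitali's covering lemma we can choose finitely
many disjoint ones $b_i$ such that the balls $5b_i$ cover this set. The
ring associated with $b_i$ has width $W_{n-j}(R_a)\le A_n$ for some
$j<n$. Let $\sigma_i$ be its extremal $n$-metric. Let $\sigma$ be the
maximum of the metrics $c_i\sigma_i$ and of $\rho\,1_{\Delta_n}ds$. The
area bound and (1) follow.

For (2), follow $\gamma$ until it meets some $\overline{5b_i}$, and then
until it reaches $\partial(12b_i)$. The second part has $\sigma$-length
at least $c_i$. Replace it by a segment, whose $\rho$-length is at most
$c_i$, and repeat. If $\partial(12b_i)$ is not reached, delete the rest
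of $\gamma$. The process stops by uniform continuity. The parts which we
keep lie in $\Delta_n$, where $\sigma\ge\rho\,ds$.
\end{proof}

Let $x\in\Lambda$ and let $t$ be small. If $\overline{12b_i}$ meets
$\overline{B(x,3t)}$, then its diameter is less than $t/10$, and
$b_i\subset B(x,4t)\setminus\Lambda$. Therefore:
\begin{equation}\label{shadow}
\begin{gathered}
\text{if $\gamma$ meets both $\overline{B(x,t)}$ and
$S^2\setminus B(x,3t)$,}\\
\text{then $\gamma^*$ has length at least $t$ in $B(x,3t)$.}
\end{gathered}
\end{equation}

\section{Bounded geometry}

We first show that $A_n$ controls every width, including those of rings
which meet $Q$. For a trapped set $\Lambda$ we write
$\Lambda_\infty=\bigcup_mf^{-m}(\Lambda)$.

\begin{lemma}\label{width}
\begin{enumerate}
\item For every $x\in S^2$ there are a constant $C_x$ and disjoint nested
rings $T_1,T_2,\dots$, surrounding $x$ and shrinking to it, such that for
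each $k$ we have $W_n(T_k)\le C_xA_n$ for all large $n$.
\item For every ring $R$ there is $C_R$ such that $W_n(R)\le C_RA_n$ for
all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x\in\Lambda$ and $T=\{t\le\dist(\cdot,x)\le3t\}$. Apply
Lemma~\ref{shield} to $\rho=t^{-1}1_{B(x,3t)}$. The balls $b_i$ with
$c_i\ne0$ are disjoint and lie in $B(x,4t)$, so $\sum c_i^2\le C$. By
\eqref{shadow}, $W_n(T)\le CA_n$ with $C$ independent of $t$.

If $f^m(x)\in\Lambda$, pull back small rings of this kind around
$f^m(x)$. This multiplies the bound by at most $d^m$.

If $x\notin\Lambda_\infty$, then for infinitely many $m$ the point
$f^m(x)$ lies in the inner disk of some $R_a$. The corresponding
pull-back of $R_a$ surrounds $x$ and has width at most $A_n$ for
$n\ge m$. These rings shrink to $x$ by expansion.

(2) Cover a core curve of $R$ by the inner disks of finitely many rings
from (1), which lie in the interior of $R$ together with their inner
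disks. A curve joining the boundary components of $R$ traverses one of
them. So $W_n(R)$ is at most the sum of their widths.
\end{proof}

\begin{definition}
We say that $f$ has \emph{bounded geometry} if $\sup A_n<\infty$.
\end{definition}

\begin{lemma}\label{compact}
Suppose that $f$ has bounded geometry. Then $\{\phi_n\}$ is relatively
compact in the group of homeomorphisms of the sphere. There is $K$ such
that every limit is $K$-quasiconformal on $\Lambda$ and conformal on
$\Lambda$.
\end{lemma}

\begin{proof}
By Lemma~\ref{width}(1) and Gr\"otzsch's inequality, for every $x$ and
$L$ there is a ring which separates a neighborhood of $x$ from two of the
points $0,1,\infty$, and whose $\phi_n$-image has modulus at least $L$
for large $n$. Hence $\{\phi_n\}$ is equicontinuous.

Suppose that a limit $\Phi$ has $\Phi(x)=\Phi(y)$ with $x\ne y$. Join $x$
and $y$ by disjoint arcs to two of the points $0,1,\infty$ which differ
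from $\Phi(x)$. The images of a ring separating these arcs have moduli
tending to zero along a subsequence, contrary to Lemma~\ref{width}(2). So
all limits are homeomorphisms.

Let $E\subset\Lambda$ be finite, with $0,1,\infty\in E$ and $\#E\ge4$.
For a homotopy class $\alpha$ of non-peripheral simple closed curves in
$S^2\setminus E$, let $\EL_n(\alpha)$ be the extremal length of
$\phi_n(\alpha)$. By Kerckhoff's formula \cite{Ke}, the least dilatation
of a map isotopic to $\phi_n$ rel $E$ is
$\sup_\alpha\EL_0(\alpha)/\EL_n(\alpha)$.

The extremal metric for $\EL_0(\alpha)$ is $\rho\,ds=|q|^{1/2}$, where
$q$ is a quadratic differential holomorphic off $E$. Normalize it so that
the infimum of the lengths in $\alpha$ is $1$. Then
$\int\rho^2=1/\EL_0(\alpha)$. Apply Lemma~\ref{shield} to $\rho$. Since
$q$ is holomorphic on $25b_i$, subharmonicity gives
$\sup_{\overline{12b_i}}\rho\le C\inf_{b_i}\mathcal M\rho$, where
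$\mathcal M$ is the Hardy--Littlewood maximal operator. The balls $b_i$
are disjoint, so
$$
\sum c_i^2\le C\int(\mathcal M\rho)^2\le C\int\rho^2 .
$$
Thus $\area(\sigma)\le C/\EL_0(\alpha)$, with $C$ independent of $E$ and
$\alpha$.

Let $\gamma\in\alpha$. If a terminal subcurve in $12b_i$ was deleted,
close up $\gamma^*$ by a segment. The $\rho$-length of this segment is at
most $c_i$. Also $c_i\le\ell_\sigma(\gamma)$, because $\gamma$ cannot lie
in $12b_i$. The balls $\overline{12b_i}$ miss $E$, so the new closed
curve belongs to $\alpha$. Hence $\ell_\sigma(\gamma)\ge1/2$ and
$\EL_0(\alpha)\le4C\EL_n(\alpha)$. Thus all $\phi_n$ are
$K_0$-quasiconformal on $\Lambda$ for one $K_0$.

Let $\phi_n\to\Phi$ along a subsequence. For fixed $E$ and large $n$, the
map $\Phi\phi_n^{-1}$ is uniformly close to the identity, and so is
isotopic rel $\phi_n(E)$ to a $2$-quasiconformal map. Hence we may take
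$K=2K_0$. Finally, let $\psi_n$ be $K_0$-quasiconformal and equal to
$\phi_n$ on $\Lambda$. Since $\phi_n$ is holomorphic near $\Lambda$, we
have $\bar\partial\psi_n=0$ almost everywhere on $\Lambda$. A limit
$\psi$ of the $\psi_n$ equals $\Phi$ on $\Lambda$. It has the same
property, because the derivatives converge weakly.
\end{proof}

\section{From bounded geometry to a rational map}

In the next two lemmas $\Lambda$ may be any trapped set. The orbit of a
point $x\notin\Lambda_\infty$ visits a compact subset of $X$ infinitely
often. By expansion, arbitrarily small neighborhoods of $x$ are mapped
onto balls of a fixed radius. In particular $\{f^n\}$ is not
equicontinuous at $x$.

\begin{lemma}\label{pull}
Let $(\Phi_m)_{m\ge0}$ and $(\Psi_m)_{m\ge0}$ be relatively compact
sequences of homeomorphisms, all $K$-quasiconformal on $\Lambda$. Suppose
that all $\Phi_{m+1}f\Phi_m^{-1}$ and $\Psi_{m+1}f\Psi_m^{-1}$ are
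rational. Then $\Psi_0\Phi_0^{-1}$ is $K^2$-quasiconformal on the sphere.
\end{lemma}

\begin{proof}
The maps $G_m=\Phi_mf^m\Phi_0^{-1}$ and $G_m'=\Psi_mf^m\Psi_0^{-1}$ are
rational. Suppose that a non-empty open set $O$ misses $\Lambda_\infty$.
On $\Phi_0(O)$ the map $G_m$ omits the three uniformly separated points
$\Phi_m(\{0,1,\infty\})$. By Montel's theorem $\{f^m\}$ is equicontinuous
on $O$, which is impossible. So $\Lambda_\infty$ is dense.

A finite set $Z\subset\Lambda_\infty$ lies in $f^{-m}(E)$ for some $m$
and some finite $E\subset\Lambda$ containing the critical values of
$f^m$. Let $\chi,\chi'$ be $K$-quasiconformal maps isotopic to
$\Phi_m,\Psi_m$ rel $E$. Lifting the isotopies gives homeomorphisms
$\tilde\chi,\tilde\chi'$ which agree with $\Phi_0,\Psi_0$ on $Z$ and
satisfy $\chi f^m=G_m\tilde\chi$ and $\chi'f^m=G_m'\tilde\chi'$. Then
$$
G_m'\circ(\tilde\chi'\tilde\chi^{-1})=(\chi'\chi^{-1})\circ G_m,
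$$
so $\tilde\chi'\tilde\chi^{-1}$ is $K^2$-quasiconformal. Let $Z$ increase
to a dense set and pass to a limit.
\end{proof}

\begin{lemma}\label{line}
Let $h$ be a homeomorphism such that $g=hfh^{-1}$ is rational, and put
$\mathcal C=h(S^2\setminus\Lambda_\infty)$. Let $l_n$ be measurable line
fields on measurable sets $Z_n$, $n\ge0$. Suppose that
$g(z)\in Z_{n+1}$ and $(g^*l_{n+1})(z)=l_n(z)$ for almost every
$z\in Z_n$. Then $Z_0\cap\mathcal C$ has zero area.
\end{lemma}

\begin{proof}
Otherwise, let $x\in Z_0\cap\mathcal C$ be a density point of this set at
which $l_0$ is approximately continuous. There are $n_k\to\infty$ with
$g^{n_k}(x)\to y\notin h(Q)$. Let $D$ be a small ball centered at $y$.
The branches of $g^{-n_k}$ on $2D$ leading back to $x$ have shrinking
images. After rescaling, a subsequence converges to a univalent map.
Hence the sets $g^{n_k}(Z_0\cap\mathcal C)$ fill $D$ in measure, and
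$l_{n_k}$ converges in measure on $D$ to a continuous line field $l$.
Since $\mathcal C$ lies in the Julia set, so does $D$. The Julia set is
therefore the whole sphere, and $g^m(D)=S^2$ for all $m\ge m_0$, say.

Let $t$ be a local conformal map between open subsets of $D$ with
$g^m\circ t=g^m$. Then $t^*l_{n_k}=l_{n_k}$ at almost every $z$ with
$z,t(z)\in Z_{n_k}$, and so $t^*l=l$. Thus for $m\ge m_0$ the field $l$
descends by $g^m$ to a line field $L_m$ on the complement of a finite
set, and $L_m=g^*L_{m+1}$.

If $g^m$ has local degree $e$ at $z\in D$, then $l$ is invariant under a
conformal rotation of order $e$ about $z$, and so $e\le2$. At $g^m(z)$
the field $L_m$ is non-singular if $e=1$ and has index $1/2$ if $e=2$. By
the Poincar\'e--Hopf formula $L_m$ has exactly four singular points.

Now $L_{m_0}=(g^j)^*L_{m_0+j}$, and the pull-back of a non-singular field
has negative index at a critical point. So every critical value of $g^j$
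is a singular point of $L_{m_0+j}$. The sets of critical values increase
with $j$, and therefore $\#P_g\le4$. But $P_f$ is infinite.
\end{proof}

\begin{lemma}\label{unique}
Two realizations of $(f,Q)$ differ by a M\"obius map.
\end{lemma}

\begin{proof}
Two realizations $h_1,h_2$ are conformal on a common trapped set
$\Lambda$. By Lemma~\ref{pull}, applied to constant sequences,
$h_2h_1^{-1}$ is quasiconformal. Its Beltrami coefficient is invariant
under $h_1fh_1^{-1}$. It vanishes almost everywhere on $h_1(\Lambda)$,
hence on $h_1(\Lambda_\infty)$. By Lemma~\ref{line} it vanishes almost
everywhere on the complement too.
\end{proof}

\begin{proposition}\label{realize}
If $f$ has bounded geometry, then $\phi_n$ converges uniformly to a
realization of $(f,Q)$.
\end{proposition}

\begin{proof}
Let $\Phi_0=\lim\phi_{n_k}$ be any limit. By Lemma~\ref{compact} we may
assume that $\phi_{n_k-j}\to\Phi_j$ for every $j\ge0$. The maps
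$\Phi_{j+1}f\Phi_j^{-1}$ are rational. By Lemma~\ref{pull} with
$\Psi_m=\Phi_{m+j}$, each $\Phi_j\Phi_0^{-1}$ is $K^2$-quasiconformal.
Hence all iterates of $\Phi_0f\Phi_0^{-1}$ are $K^2$-quasiregular.
Sullivan's straightening theorem \cite{Su}, \cite[Chapter~5]{BF} says
that such a map is quasiconformally conjugate to a rational map. So there
is $h$ such that $g=hfh^{-1}$ is rational and all $\Phi_jh^{-1}$ are
quasiconformal.

Let $\mu_j$ be the Beltrami coefficient of $\Phi_jh^{-1}$. Then
$\mu_j=g^*\mu_{j+1}$. Since all $\Phi_j$ are conformal on $\Lambda$, all
$\mu_j$ agree almost everywhere on $h(\Lambda)$. Pulling back, we get
$\mu_0=\mu_1$ almost everywhere on $h(\Lambda_\infty)$. On the complement
both vanish almost everywhere, by Lemma~\ref{line} applied to the line
fields of the $\mu_j$.

Thus $\Phi_1\Phi_0^{-1}$ is a M\"obius map fixing $0,1,\infty$, and
$\Phi_0f\Phi_0^{-1}$ is rational. Its rotation domains lie in
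$\Phi_0(Q)$, because a disk in a rotation domain has pull-backs which do
not shrink. So $\Phi_0$ is a realization. By Lemma~\ref{unique} it is the
only limit of $(\phi_n)$.
\end{proof}

\section{No Thurston lamination implies bounded geometry}

The two extra properties in the next statement will be used in \S7.

\begin{proposition}\label{lam}
If $f$ does not have bounded geometry, then it has a Thurston lamination
$\nu$. The diameters of the leaves are bounded below, and the following
hold.
\begin{enumerate}
\item For each $x\in S^2$, almost no leaf passes through $x$.
\item Let $R$ be any ring. For $1\le i\le k$, let $c_i\ge0$, and let
$S_i$ be a compact set which contains no critical point of $f^{m_i}$ and
on which $f^{m_i}$ is at most $N$-to-one. Give the weight $c_i$ to a
curve in $S_i$ whose $f^{m_i}$-image traverses $R$. Let $c(\gamma)$ be
the largest total weight of non-overlapping subcurves of $\gamma$ of this
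kind. Then
$$
\int c\,d\nu\le\Big(NC_R\sum c_i^2\Big)^{1/2}.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The measure.} Since $A_n\to\infty$, there are an index $a$ and
infinitely many $n$ with $W_n(R_a)=A_n$. We use only these $n$. Represent
$\phi_n(R_a)$ conformally as a flat cylinder of circumference $1$ and
height $1/A_n$. Let $\nu_n$ be the uniform probability measure on its
vertical segments, regarded as curves in $R_a$. Their diameters are at
least the number $\epsilon$ of Lemma~\ref{rings}. By the Cauchy--Schwarz
inequality, every $(n-m)$-metric $\sigma$ satisfies
\begin{equation}\label{cs}
\int\ell_\sigma(f^m(\gamma))\,d\nu_n(\gamma)\le
\Big(\frac{d^m\area(\sigma)}{A_n}\Big)^{1/2}.
\end{equation}

By \eqref{cs} and Lemma~\ref{width}(2), the mean number of
non-overlapping subcurves traversing a ring $R$ is at most $C_R^{1/2}$.
For each $j$ there are finitely many rings such that every curve of
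diameter at least $1/j$ has a subcurve traversing one of them. So the
least number of pieces of diameter at most $1/j$ into which $\gamma$ can
be cut has $\nu_n$-mean bounded in $n$.

A set of curves on which each of these numbers is bounded is relatively
compact, and the space of curves is complete and separable \cite{AB}. By
Markov's inequality $(\nu_n)$ is tight. Pass to a subsequence converging
weakly to a probability measure $\nu$. We shall repeatedly use that
$\int F\,d\nu\le\liminf\int F\,d\nu_n$ for lower semicontinuous $F\ge0$.

\emph{Proof of \textup{(L1)}.} Suppose that $f^m(\gamma)$ and
$f^m(\gamma')$ cross for two leaves $\gamma,\gamma'$. The two conditions
in the definition of crossing are open. So there are a quadrilateral and
$\kappa>0$ such that, for large $n$ and for each pair of opposite sides,
the curves whose $f^m$-images join these sides within the quadrilateral
have $\nu_n$-measure at least $\kappa$. For one of the two pairs there is
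an $(n-m)$-metric of area at most $1$ in which all joining curves have
length at least $1$. Then \eqref{cs} gives $\kappa^2\le d^m/A_n$, which
is false for large $n$.

\emph{Proof of \textup{(2)} and \textup{(L2)}.} Since $f^{m_i}$ is
locally injective near the compact set $S_i$, it is at most $N$-to-one on
an open set $O_i\supset S_i$. Replacing $S_i$ by $O_i$ increases $c$ and
makes it lower semicontinuous. Let $\sigma_i$ be the extremal
$(n-m_i)$-metric of $R$. The $n$-metric
$$
\sigma=\max_i\ c_i\,1_{O_i}\,(f^{m_i})^*\sigma_i
$$
has area at most $NC_RA_n\sum c_i^2$, and $c\le\ell_\sigma$. Now
\eqref{cs} with $m=0$ gives (2). For (L2), take $N=1$ and let the $S_i$
be pull-backs of a closed Jordan disk in $X$ containing $R$ in its
interior.

\emph{Proof of \textup{(1)}.} Take $k$ of the rings in
Lemma~\ref{width}(1), so small that every leaf through $x$ has subcurves
traversing all of them. The average of their extremal metrics has area at
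most $C_xA_n/k$. By \eqref{cs}, the leaves through $x$ have measure at
most $(C_x/k)^{1/2}$. Let $k\to\infty$.

\emph{Proof of \textup{(L3)}.} Fix $m$ and a quasiconformal map $\psi$.
For small $t$, cover $\Lambda$ by balls $B_s=B(x_s,t)$ whose centers form
a maximal $t$-separated subset of $\Lambda$. The balls $4B_s$ have
bounded overlap. Put
$$
\tau_s=\diam\psi(B_s),\qquad
F_t(\gamma)=\sum_{B_s\cap\gamma\ne\emptyset}\tau_s,\qquad
\rho=t^{-1}\sum_s\tau_s1_{3B_s}.
$$
The function $F_t$ is lower semicontinuous. Let $\sigma$ be the
$(n-m)$-metric which Lemma~\ref{shield} associates with $\rho$. By
\eqref{shadow}, $F_t\le\ell_\sigma$ on curves of diameter greater than
$6t$. For small $t$ this applies to the $f^m$-images of all curves of
diameter at least $\epsilon$.

If $\overline{12b_i}$ meets $3B_s$, then
$b_i\subset4B_s\setminus\Lambda$. Moreover
$\tau_s^2\le C\area\psi(B_s)$, since $\psi$ is quasiconformal. Therefore
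\begin{align*}
\sum c_i^2&\le Ct^{-2}\sum_s\tau_s^2\area(4B_s\setminus\Lambda)\\
&\le C\int_{0<\dist(z,\Lambda)<4t}t^{-2}\area\psi(B(z,5t))=:e(t).
\end{align*}
Up to bounded factors the integrands are averages of the Jacobian of
$\psi$, so they are uniformly integrable. The area of the domain of
integration tends to zero. Hence $e(t)\to0$.

For fixed $t$ we have $A_n^{-1}\int\rho^2\to0$, so \eqref{cs} gives
$$
\int F_t(f^m(\gamma))\,d\nu\le(d^me(t))^{1/2}.
$$
The set $\psi(f^m(\gamma)\cap\Lambda)$ is covered by sets whose diameters
add up to $F_t(f^m(\gamma))$. By Fatou's lemma it has zero linear measure
for almost every $\gamma$.
\end{proof}

\section{Rational maps have no Thurston lamination}

\begin{proposition}\label{nec}
If $(f,Q)$ has a realization $h$, then $f$ is expanding off $Q$ and has
no Thurston lamination.
\end{proposition}

\begin{proof}
Let $g=hfh^{-1}$. By the Shrinking Lemma \cite{LM}, the pull-backs of a
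closed disk which misses $P_g$ and the rotation domains have diameters
tending to zero. So $f$ is expanding off $Q$.

Suppose that $\nu$ is a Thurston lamination. Take a trapped set $\Lambda$
for which (L3) holds and on which $h$ is conformal, and put
$\mathcal C=h(S^2\setminus\Lambda_\infty)$. Transport $\nu$ by $h$ and
keep its name. It satisfies (L1) and (L2) for $g$. Since $h$ agrees on
$\Lambda$ with a quasiconformal map, (L3) shows that, for almost every
$\gamma$, all the sets $g^m(\gamma)\cap h(\Lambda)$ have zero linear
measure. Hence so does $\gamma\setminus\mathcal C$.

We claim that every positive continuous function $\rho$ satisfies
\begin{equation}\label{l2}
\int\Big(\int_\gamma\rho\,ds\Big)d\nu(\gamma)\le
C\Big(\int\rho^2\Big)^{1/2}.
\end{equation}
Every orbit in $\mathcal C$ visits a fixed compact subset of $h(X)$
infinitely often. Apply Koebe's theorem at these times, as in the proof
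of Lemma~\ref{rings}. We obtain finitely many rings in disks of $h(X)$
such that, for every $z\in\mathcal C$ and some arbitrarily small $r$, a
pull-back of one of them separates $\overline{B(z,5r)}$ from
$S^2\setminus B(z,12r)$.

Given $t>0$, Vitali's lemma yields countably many disjoint balls
$b_i=B(z_i,r_i)$ of this kind, with $r_i<t$, such that the $5b_i$ cover
$\mathcal C$. Give the ring of $b_i$ the weight $r_i\rho(z_i)$, and let
$c_t$ be the resulting function on curves. By (L2), applied to each of
the finitely many rings, and by monotone convergence,
\begin{equation}\label{ct}
\limsup_{t\to0}\int c_t\,d\nu\le C\Big(\int\rho^2\Big)^{1/2}.
\end{equation}

Suppose that $\gamma\setminus\mathcal C$ has zero linear measure. Let
$\alpha$ be a subcurve of $\gamma$ with ends $a,a'$, and put
$L=\dist(a,a')$. For almost every $y\in(50t,L)$, some point of $\alpha$
at distance $y$ from $a$ lies in a ball $5b_i$. Since
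$a\notin\overline{12b_i}$, a subcurve of $\alpha$ in $\overline{12b_i}$
traverses the ring of $b_i$. On this subcurve the distance from $a$ stays
in $I_y=[y-24r_i,y+24r_i]$. By Vitali's lemma on the line, there are
disjoint intervals $I_y$ of total length at least $(L-50t)/5$. The
corresponding subcurves are disjoint. So
$$
\liminf_{t\to0}c_t(\alpha)\ge\frac L{240}\min_\alpha\rho .
$$
Summing over fine partitions of $\gamma$, we get
$\int_\gamma\rho\,ds\le240\liminf c_t(\gamma)$. Now \eqref{ct} and
Fatou's lemma prove \eqref{l2}.

By \eqref{l2}, almost every leaf is rectifiable, and the $\nu$-average
$\mathfrak m$ of arc length on the leaves is a non-zero finite measure,
absolutely continuous with respect to area.

Let $Z_n$ be the set of points at which $g^n\circ\gamma$ has a non-zero
derivative, at an interior parameter, for some parametrization of some
leaf $\gamma$. Two curves with transverse derivatives at a common point
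cross. So by (L1) the tangent lines define a line field $l_n$ on $Z_n$.
Its graph is an analytic set, so it is measurable. Away from the critical
points, $g(Z_n)\subset Z_{n+1}$ and $g^*l_{n+1}=l_n$. But $\mathfrak m$
is carried by $Z_0\cap\mathcal C$, so this set has positive area. This
contradicts Lemma~\ref{line}.
\end{proof}

Propositions~\ref{realize}, \ref{lam} and \ref{nec}, together with
Lemma~\ref{unique}, prove the Main Theorem.

\section{Thurston laminations and Thurston obstructions}

\begin{proof}[Proof of Corollary~\ref{thin}]
By Proposition~\ref{realize} it is enough to exclude the measure $\nu$ of
Proposition~\ref{lam}. A leaf which is not contained in $J_f$ has a
non-constant subcurve which some iterate maps into $\Lambda$. So by (L3)
almost every leaf lies in $J_f$. Its image contains an arc, and therefore
meets the given countable set. This contradicts Proposition~\ref{lam}(1).

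The boundary of a complementary component of a locally connected
continuum has a countable base of relatively open sets with finite
relative boundaries \cite[\S61.II]{Ku}. The union of these finite sets
meets every arc in it. This proves the last assertion.
\end{proof}

For Theorem~\ref{jordan} we use two known results, in the form in which
they are stated in \cite{CT1}.
\begin{itemize}
\item[(A)] (McMullen \cite[Appendix~B]{Mc}.) Let $g$ be rational with
$P_g$ infinite, and let $P\supset P_g$ be closed and forward invariant.
A Thurston obstruction in $S^2\setminus P$ contains, up to homotopy, a
curve in a rotation domain.
\item[(B)] (\cite{ZJ,CT1}.) Let $F$ be a branched covering such that the
accumulation set of $P_F$ is a non-empty finite union of attracting
cycles, near which $F$ is holomorphic. If $F$ has no Thurston obstruction
in $S^2\setminus P_F$, then $\phi F=G\psi$ for a rational map $G$ and
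homeomorphisms $\phi,\psi$. These are holomorphic near the cycles and are
isotopic rel the union of $P_F$ and a neighborhood of the cycles.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{jordan}]
By the Main Theorem and (A), it remains to show that $f$ has bounded
geometry if it has no Thurston obstruction. Write
$Q=E\cup\bigcup\overline{D_i}$ with $E$ finite. No point of $E$ is a
periodic critical point. Indeed such a point would be super-attracting,
and the lifts of small curves winding many times around it would not
shrink.

\emph{Step 1: a sub-hyperbolic model.} Choose disjoint topological charts
$\{|z|\le3\}$, missing $E$, in which $D_i=\{|z|<1\}$. Put
$D_i^+=\{|z|<2\}$ and $X^+=X\setminus\bigcup\overline{D_i^+}$. Let
$\theta$ be a homeomorphism which is the identity outside the charts and
maps $\{2\le|z|\le3\}$ radially onto $\{1/2\le|z|\le3\}$ in each of them.
We also require that $\theta$ map a neighborhood of $\overline{D_i}$
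conformally into a small disk on which $f$ is univalent. Put
$F=f\theta$.

The map $F$ has the same critical values as $f$, and $P_F\subset Q$. It
sends each $\overline{D_i^+}$ into some $D_j$ and is univalent near
$\overline{D_i}$. So every cycle of disks contains an attracting cycle of
$F$ which attracts these disks. Every component of $Q$ meets $P_F$. For
each cycle of disks, choose a critical value whose orbit enters it, and
choose $\theta$ so that the attracting cycle avoids the point of first
entry. Then all these attracting cycles lie in the accumulation set of
$P_F$.

Suppose that $F$ has a Thurston obstruction $\Gamma$. We may assume that
its matrix is irreducible. Then, for every $n$, each of its curves is
homotopic to a component of $F^{-n}(\Gamma)$. For large $n$ these
components lie in $X^+$, so we may assume $\Gamma\subset X^+$. Curves in
$X$ which are homotopic in $S^2\setminus P_F$ are homotopic in $X$,
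because every component of $Q$ meets $P_F$. The $f$-lifts of $\Gamma$ are
the $\theta$-images of its $F$-lifts, and are radially homotopic to them
in $X$. So $\Gamma$ is a Thurston obstruction for $f$, a contradiction.

Hence (B) gives $\phi F=G\psi$. After lifting the isotopy finitely many
times, we may assume that it is rel $S^2\setminus X^+$. The rational map
$G$ is sub-hyperbolic, and its attracting cycles lie in
$\bigcup\phi(D_i)$.

\emph{Step 2: comparison of $f$ and $G$.} Put
$\Sigma_m=G^{-m}(\phi(X^+))$ and $Y_m=f^{-m}(X)$. Both sequences
decrease. Let $p_t$ be a radial isotopy with $p_0=\mathrm{id}$,
$p_t(X^+)\subset X$ and $p_1(X^+)=X$. Put $u_0=p_1\phi^{-1}$.

On $\Sigma_1$ we have $f\theta\psi^{-1}=\phi^{-1}G$. Lifting $p_t$ by the
covering $f:Y_1\to X$ deforms $\theta\psi^{-1}$ to a homeomorphism
$u_1:\Sigma_1\to Y_1$ with $fu_1=u_0G$. As maps from $\Sigma_1$ to $X$,
$$
u_0\simeq\phi^{-1}\simeq\psi^{-1}\simeq\theta\psi^{-1}\simeq u_1,
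$$
and the tracks of this homotopy form an equicontinuous family of paths.
Repeated lifting gives homeomorphisms $u_m:\Sigma_m\to Y_m$ with
$f^mu_m=u_0G^m$, and homotopies in $Y_m$ from $u_m|\Sigma_{m+1}$ to
$u_{m+1}$. Their tracks, said to have level $m$, are lifts by $f^m$ of
tracks of level $0$.

Call a curve in $Y_j$ \emph{$j$-short} if its $f^j$-image has diameter
less than $\eta$. Fix $l$ with $\epsilon_l<\eta/2$. Two consecutive
$(j+l)$-short curves then form a $j$-short curve. By equicontinuity there
is $k$, independent of $j$, such that a concatenation of tracks of levels
$j,\dots,j'$, with $j'<j+l$, can be cut into at most $k$ curves which are
$j$-short. By descending induction on $j$, a concatenation of tracks of
levels $j,\dots,m-1$ can be cut into at most $2k$ such curves. Hence
\begin{equation}\label{cauchy}
\dist(u_j,u_m)\le2k\epsilon_j\quad\text{on }\Sigma_m,\qquad j<m.
\end{equation}

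The curves $\phi(\partial D_i^+)$ miss $P_G$, so $\overline{\Sigma_m}$ is
a compact surface with boundary. The cluster set of $u_m$ at each of its
points is connected and finite. Thus $u_m$ extends to a continuous map of
$\overline{\Sigma_m}$ onto
$\overline{Y_m}=S^2\setminus f^{-m}(\bigcup D_i)$. By \eqref{cauchy} the
extensions have a common modulus of continuity.

Let $Y_m'$ be $\overline{Y_m}$ with the critical points of $f^m$ removed.
A point $z\in Y_m'$ has only one preimage under $u_m$. Otherwise there
would be distinct points of $Y_m$ arbitrarily near $z$ with the same
$f^m$-image. So $H_m=u_m^{-1}$ is continuous on $Y_m'$, and
$G^mH_m=u_0^{-1}f^m$.

\emph{Step 3: the leaves.} Suppose that bounded geometry fails, and take
$\nu$ from Proposition~\ref{lam}. By (L3) and Proposition~\ref{lam}(1),
almost every leaf $\gamma$ lies in every $Y_m'$. By the common modulus of
continuity, $\diam H_m(\gamma)\ge\kappa$ for some $\kappa>0$ independent
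of $m$ and $\gamma$.

Cover $\overline X$ by finitely many small balls $B_a$ centered in
$\overline X$. Each set $u_0^{-1}(\overline{3B_a})$ lies in a ball
$B_a'$ such that $2B_a'$ misses $\bigcup\phi(\overline{D_i})$ and
contains at most one point of $\phi(E)$. Since $E$ contains no periodic
critical point, the pull-backs of $2B_a'$ by $G$ have degrees bounded by
some $N$. The distortion lemma for maps of bounded degree \cite{CJY}
gives $(\diam P)^2\le C\area(P)$ for the components $P$ of
$G^{-m}(B_a')$. Almost every $G$-orbit tends to an attracting cycle, so
$$
s_m:=\sum_a\sum_P(\diam P)^2\le
C\sum_a\area G^{-m}(B_a')\longrightarrow0 .
$$

Cut $\gamma$ into consecutive subcurves whose $f^m$-images start in some
$B_a$, stay in $\overline{3B_a}$ and, except for the last one, end on
$\partial(3B_a)$. Each of them lies in a set $H_m^{-1}(P)$. The images of
all but the last traverse the corresponding rings
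$\overline{2B_a}\setminus B_a$. The numbers $\diam P$ attached to these
subcurves add up to at least $\kappa$, and the last one is at most
$s_m^{1/2}$.

The sets $H_m^{-1}(P)$ are locally compact, and $f^m$ is at most
$N$-to-one on each of them. Exhaust them by compact sets, and for each
$a$ apply Proposition~\ref{lam}(2) with weights $\diam P$. We obtain
$\kappa\le Cs_m^{1/2}$ with $C$ independent of $m$. This is false for
large $m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{example}]
Regard the sphere as the flat pillow
$\mathbb R^2/\langle2\mathbb Z^2,\,z\mapsto-z\rangle$, the double of the
unit square. Let $M$ be a large odd integer. Let $a$ be an odd piecewise
linear homeomorphism of $\mathbb R$ with $a(x+1)=a(x)+M$, whose slope is
$3M$ near the integers and at least $M/2$ everywhere. The map
$$
f_0(x,y)=(a(x),3My)
$$
is a branched covering whose critical values are the four corners, which
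are fixed. It is holomorphic near the vertical edges and preserves the
left edge $e$.

Choose a segment $I=\{0\}\times[s,s']$ in the interior of $e$, with $s$
normal in every base. The $f_0$-orbit of $(0,s)$ is dense in $e$. Let
$O'\supset I$ be a disk in $\{|x|<1/4\}$ whose closure misses the
horizontal edges. Let $\beta$ be a piecewise linear branched covering of
degree two, equal to the identity outside a compact subset of $O'$, whose
critical values are the ends of $I$. It is obtained by opening $I$ into a
disk and mapping this disk onto the complement of $I$. These choices do
not depend on $M$.

Let $O$ be a component of $f_0^{-1}(O')$ on which $|a(x)-2|<1/4$. Put
$f=\beta f_0$ on $O$ and $f=f_0$ elsewhere. Then $P_f$ consists of $e$
and the two right corners, and $f$ is holomorphic near $P_f$. Lifting by
$f$ multiplies flat lengths by at most $C/M$. So $f$ is expanding off
$P_f$ if $M$ is large.

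Up to homotopy, the only multicurve in $S^2\setminus P_f$ is the circle
$\{x=1/2\}$. Its preimage consists of $M$ parallel circles of degree $3M$
and a trivial curve in $O$. The eigenvalue is $1/3$, so there is no
Thurston obstruction.

Let $A$ be the annulus $\{0<y<1\}$. Of its $3M$ horizontal bands of equal
height, all but one miss $O$ and cover $A$ with degree $M$. So $A$
contains $(3M-1)^n$ disjoint essential annuli which $f^n$ maps onto $A$
as coverings of degree $M^n$.

Suppose that $\phi f=g\psi$, with $g$ rational and $\psi$ isotopic to
$\phi$ rel $P_f$. Lifting gives $\phi f^n=g^n\psi_n$ with $\psi_n=\phi$
on $P_f$. The $\psi_n$-images of the above annuli are disjoint, and they
separate the $\phi$-images of the two upper corners from those of the two
lower corners. Their moduli add up to
$(3-1/M)^n\operatorname{mod}\phi(A)$, which is unbounded. This
contradicts Gr\"otzsch's inequality.
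\end{proof}

\begin{thebibliography}{CJY}

\bibitem[AB]{AB} M.~Aizenman and A.~Burchard, \emph{H\"older regularity
and dimension bounds for random curves}, Duke Math. J. 99 (1999).

\bibitem[BF]{BF} B.~Branner and N.~Fagella, \emph{Quasiconformal surgery
in holomorphic dynamics}, Cambridge Univ. Press, 2014.

\bibitem[Ca]{Ca} J.~W. Cannon, \emph{The combinatorial Riemann mapping
theorem}, Acta Math. 173 (1994).

\bibitem[CJY]{CJY} L.~Carleson, P.~Jones and J.-C. Yoccoz, \emph{Julia and
John}, Bol. Soc. Brasil. Mat. 25 (1994).

\bibitem[CJS]{CJS} G.~Cui, Y.~Jiang and D.~Sullivan, \emph{On
geometrically finite branched coverings II: Realization of rational
maps}, in Complex Dynamics and Related Topics, International Press, 2004.

\bibitem[CT1]{CT1} G.~Cui and L.~Tan, \emph{A characterization of
hyperbolic rational maps}, Invent. Math. 183 (2011); arXiv:math/0703380.

\bibitem[CT2]{CT2} G.~Cui and L.~Tan, \emph{Hyperbolic-parabolic
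deformations of rational maps}, Sci. China Math. 61 (2018).

\bibitem[DH]{DH} A.~Douady and J.~H. Hubbard, \emph{A proof of Thurston's
topological characterization of rational functions}, Acta Math. 171
(1993).

\bibitem[HP1]{HP1} P.~Ha\"issinsky and K.~Pilgrim, \emph{Coarse expanding
conformal dynamics}, Ast\'erisque 325 (2009).

\bibitem[HP2]{HP2} P.~Ha\"issinsky and K.~Pilgrim, \emph{Thurston
obstructions and Ahlfors regular conformal dimension}, J. Math. Pures
Appl. 90 (2008).

\bibitem[HK]{HK} J.~Heinonen and P.~Koskela, \emph{Definitions of
quasiconformality}, Invent. Math. 120 (1995).

\bibitem[Ka]{Ka} J.~Kahn, \emph{A priori bounds for some infinitely
renormalizable quadratics: I}, arXiv:math/0609045.

\bibitem[Ke]{Ke} S.~Kerckhoff, \emph{The asymptotic geometry of
Teichm\"uller space}, Topology 19 (1980).

\bibitem[Ku]{Ku} K.~Kuratowski, \emph{Topology}, Vol.~II, Academic Press,
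1968.

\bibitem[LM]{LM} M.~Lyubich and Y.~Minsky, \emph{Laminations in
holomorphic dynamics}, J. Differential Geom. 47 (1997).

\bibitem[Mc]{Mc} C.~McMullen, \emph{Complex dynamics and
renormalization}, Ann. of Math. Studies 135, 1994.

\bibitem[Mi]{Mi} J.~Milnor, \emph{Thurston's algorithm without critical
finiteness}, in Problems in Holomorphic Dynamics, Stony Brook IMS
Preprint 1992/7.

\bibitem[RL]{RL} J.~Rivera-Letelier, \emph{Rational maps with decay of
geometry: rigidity, Thurston's algorithm and local connectivity}, Stony
Brook IMS Preprint 2000/9.

\bibitem[Su]{Su} D.~Sullivan, \emph{Conformal dynamical systems}, in
Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem[Th]{Th} D.~Thurston, \emph{A positive characterization of
rational maps}, Ann. of Math. 192 (2020).

\bibitem[Wa]{Wa} X.~Wang, \emph{A decomposition theorem for Herman maps},
Adv. Math. 267 (2014).

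\bibitem[Zh]{Zh} G.~Zhang, \emph{Dynamics of Siegel rational maps with
prescribed combinatorics}, arXiv:0811.3043.

\bibitem[ZJ]{ZJ} G.~Zhang and Y.~Jiang, \emph{Thurston type theorem for
sub-hyperbolic rational maps}, arXiv:0811.3042; published as
\emph{Combinatorial characterization of sub-hyperbolic rational maps},
Adv. Math. 221 (2009).

\end{thebibliography}

\end{document}
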